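# The Vafa–Witten formula in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a smooth projective surface with $b_1=0$ and $p_g>0$. We compute the virtual $\chi_y$-genera of the moduli spaces of stable sheaves on $S$, in every rank, in terms of Seiberg–Witten invariants and theta functions. In rank two this proves the formula of Vafa and Witten and its refinement by Göttsche and Kool. In general it proves a conjecture of Göttsche, Kool and Laarakker. We also determine the vertical Vafa–Witten series in every rank, and show that the two families of series are exchanged by $\tau\mapsto-1/\tau$. The proofs rest on a closed formula for all descendent integrals, obtained from a $p$-adic version of an argument of Feehan, Kronheimer, Leness and Mrowka.

## 1. Introduction

Throughout, $(S,H)$ is a smooth polarized complex surface with $b_1=0$ and $p_g>0$. Write $K=K_S$ and $\chi=\chi(\mathcal O_S)$, so that $e(S)=12\chi-K^2=b_2+2$. Only finitely many classes $\beta$ have $SW(\beta)\ne0$. They satisfy $\beta^2=\beta K$ and $SW(K-\beta)=(-1)^\chi SW(\beta)$ [Mo, §6.3].

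Let $M$ be the moduli space of Gieseker semistable sheaves with rank $r$, fixed determinant $c_1$ and second Chern class $c_2$. Its virtual dimension is
$$\mathrm{vd}=2rc_2-(r-1)c_1^2-(r^2-1)\chi .$$
When all its points are stable, put $\widehat\chi_{-y}(M)=y^{-\mathrm{vd}/2}\chi^{\rm vir}_{-y}(M)$ [FG]. At $y=1$ this is the virtual Euler characteristic.

Put $q=e^{2\pi\mathrm i\tau}$, $y=e^{2\pi\mathrm iz}$ and $\epsilon=e^{2\pi\mathrm i/r}$. Let $\theta(u|\tau)$ be the odd Jacobi theta function, with zeros $\mathbb Z+\mathbb Z\tau$, and let
$$\Theta_\ell=\eta(\tau)^{-r}\sum_{k\in(\mathbb Z+\ell/r)^r,\ \sum k_j=0}q^{|k|^2/2}\,y^{\sum jk_j}.$$
For $I\subset\{1,\dots,r-1\}$ put $\|I\|=\sum_{j\in I}j$.

### 1.1 Previous results

The Vafa–Witten partition function [VW], as defined in [TT, T], has a *horizontal* part, given by the numbers $\widehat\chi_{-y}(M)$, and a *vertical* part. For prime $r$ there is nothing else [T].

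**The horizontal part.** Göttsche and Kool conjectured formulas for $r=2$ [GK1], refining the prediction of [VW], and for $r=3$ [GK2]. Göttsche, Kool and Laarakker conjectured the shape of the formula in every rank, and its $S$-duality with the vertical part [GKL, Conjectures 1.10 and 1.13].

K3 surfaces and some elliptic surfaces are classical, and Kuhn, Leigh and Tanaka proved a blow-up formula [KLT]. Mochizuki's formula [Mo], recently strengthened in [PU], allows computer checks in low dimension. To my knowledge the conjectures were open for surfaces of general type, even for $r=2$. Göttsche, Nakajima and Yoshioka computed the rank two Donaldson invariants [GNY2]. Joyce has announced a structure theorem in all ranks as work in progress [J].

**The vertical part.** For $H_1(S,\mathbb Z)=0$, Laarakker [L] showed that it is a known series to the power $\chi$, times
$$C_\emptyset^{K^2}\sum_{\sum j\beta_j\equiv c_1\ (r)}\ \prod_{j=1}^{r-1}SW(\beta_j)\prod_{i\le j}C_{ij}^{\beta_i\beta_j}$$
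for universal series $C_\emptyset,C_{ij}$. Put $C_I=C_\emptyset\prod_{i\le j\in I}C_{ij}$. Arbesfeld, Kool and Laarakker [AKL, Theorem 1.6] proved $C_{ij}=C_{r-j,r-i}$ and, in Fourier-transformed form,
$$\sum_{\|I\|\equiv\ell\ (r)}C_I^{-1}=\Theta_\ell .\tag{1.1}$$
These relations determine the series for $r=2$, but not in higher rank.

### 1.2 New results

Let $X(u)=\theta(u+\frac z2|\frac\tau r)/\theta(u-\frac z2|\frac\tau r)$. Call $(u_1,\dots,u_{r-1})$ *admissible* if
$$X(u_j+j/r)=X(u_j),\qquad u_j+u_{r-j}=\tau/r-1 .$$
The *standard* system has $u_j=\frac{\tau}{2r}-\frac14-\frac j{2r}+O(q^{1/2r})$. Its coefficients are Laurent polynomials in $y^{1/2}$, by (6.2), so $y=1$ is allowed.

Given $I$, put $t_0=z/2$, and put $t_j=u_j+j/r$ for $j\in I$ and $t_j=u_j$ otherwise. Define
$$f_I=(-1)^{|I|}e^{-\pi\mathrm i(r-1)\|I\|/r}\prod_{0\le i<j<r}\theta\big(t_j-t_i\big|\tfrac\tau r\big),\qquad D_I=\frac{\sum_Jf_J}{\Theta_0\,f_I}.$$
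There are unique $D_{ij}$ with $D_I=D_\emptyset\prod_{i\le j\in I}D_{ij}$. Finally let
$$\Phi=\prod_{n\ge1}(1-q^{n/r})^{-10}(1-q^{n/r}y)^{-1}(1-q^{n/r}y^{-1})^{-1}.$$

**Theorem 1.** *Let $r\ge2$, and suppose that all points of $M$ are stable. For any admissible system, $\widehat\chi_{-y}(M)$ is the coefficient of $q^{\mathrm{vd}/2r+rK^2/24}$ in*
$$r^{2-\chi}\,\Phi^\chi\,D_\emptyset^{K^2}\sum_{\beta_1,\dots,\beta_{r-1}}\ \prod_j\epsilon^{j\beta_jc_1}SW(\beta_j)\prod_{i\le j}D_{ij}^{\beta_i\beta_j}.$$

**Theorem 2.** *For the admissible system specified in §7.3, and for all $I$,*
$$D_I(-1/\tau,z/\tau)=(r\tau/\mathrm i)^{1/2}\,e^{-\pi\mathrm i(r^3-r)z^2/12\tau}\,C_I(\tau,z).$$
*In particular $C_{ij}(\tau,z)=D_{ij}(-1/\tau,z/\tau)$.*

These theorems prove [GKL, Conjectures 1.10 and 1.13], with the $y$-refinement and with explicit series. The individual series can have finite monodromy, as already in the conjectural rank three formula. Conjecture 1.13 is therefore understood with a choice of branch.

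For $r=2$, put $\theta_\pm=\sum_n(\pm1)^nq^{n^2/4}y^{n/2}$. Then
$$D_\emptyset=2\eta^2/\theta_+,\qquad D_{11}=\theta_+/\theta_- .$$
This is the conjecture of [GK1]. Together with [AKL], it completes the proof of the formula of Vafa and Witten when there are no strictly semistable objects.

The third result, Theorem 3 below, is a closed formula for all descendent integrals. It gives the algebraic form [GK3] of the Mariño–Moore conjecture on $SU(r)$ Donaldson invariants.

I do not treat twisted sheaves or Joyce–Song Higgs pairs, and I do not prove the transformation law of the total partition function [GKL, Conjecture 1.9]. Nor do I rewrite the answer in the special forms proposed in [GK2, GKL] for $r=3,4,5$.

### 1.3 The method

In [FKLM], one Donaldson invariant is computed from the $PU(2)$-monopole cobordism with two different values of an auxiliary class $\Lambda$. Comparing the answers gives superconformal simple type.

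Mochizuki's formula is the algebraic form of that cobordism, and changing $\Lambda$ amounts to twisting the sheaves by a line bundle. As in [GNY2], we rewrite the formula as a sum of residues: one main residue, and others at superconformal points. We then compare *infinitely many* values of $\Lambda$. The invariant and the main residue stay fixed. The other residues tend to zero $p$-adically, for any prime $p$ dividing $2r-1$. Their sum is therefore zero.

Several other ideas are borrowed. The loop equation of §3 is Nekrasov's $qq$-character [N]. The reduction to curves in §4 is as in [OP]. The curve of §7 and its degenerations come from [DW, NO]. As I recall it, Joyce's announced approach also uses independence of the twist.

## 2. All descendent integrals

### 2.1 Insertions

For a $K$-theory class $E$ on $S\times B$, define linear forms $\rho,\sigma,\zeta$ on $\mathbb C[x]$ by their values on $x^j/j!$:

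- $\rho$ gives $\mathrm{ch}_j(E|_{\mathrm{pt}\times B})$;
- $\sigma$ gives the component of $\mathrm{ch}_{j+1}(E)$ in $H^2(S)\otimes H^{2j}(B)$;
- $\zeta$ gives $\mathrm{ch}_j(R\Gamma E)$.

Let $g,\nu$ be scalar power series and $\phi$ an $H^2(S)$-valued power series, all with indeterminate coefficients. Identities are read coefficientwise in these indeterminates. Using the intersection form in the middle term, put
$$\mathcal I=\mathcal I(g,\phi,\nu)=\exp\big(\zeta(g)+\sigma(\phi)+\rho(\nu)\big).$$
For $\xi\in H^2(S,\mathbb Q)$ we have $\mathcal I(E\otimes e^\xi)=\mathcal I^\xi(E)$, where
$$\mathcal I^\xi=\mathcal I\big(g,\ \phi+\xi g,\ \nu+\xi\phi+\tfrac12\xi(\xi-K)g\big).$$

Write $\operatorname{tr}k(\cdot)$ for the sum of $k$ over Chern roots. Grothendieck–Riemann–Roch gives
$$\operatorname{tr}k(R\mathrm{Hom}(E',E))=\big(\zeta\rho'+\rho\zeta'-\sigma\sigma'+\rho\,K\sigma'-\chi\rho\rho'\big)\big(k(x-x')\big),\tag{2.1}$$
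where primed forms belong to $E'$ and act on $x'$.

On $S\times M$ we normalize the universal sheaf by a formal twist from $M$, so that $\rho(x)=ra$ for a scalar $a$, the *centre*.

Mochizuki [Mo, §7.3] defines the integrals $\int_M$ of such insertions for all Chern classes. They equal $\int_{[M]^{\rm vir}}$ when all points are stable, and they are compatible with twisting by $\mathcal O(H)$. (Our $\int_M$ is $r$ times his integral over the stack of oriented sheaves.)

### 2.2 The formula

Take parameters $\gamma,\kappa$, and put $p=-\gamma^2$ and $x=b+\gamma(w+w^{-1})$. A bar denotes $w\mapsto1/w$. The symbol $\operatorname{Res}$ denotes the coefficient of $dx/x$ at $x=w=\infty$. For a function $f(x)$ write
$$f=f_0+f_++f_-,\qquad f_+(w)=\sum_{n>0}f_nw^n,\qquad f_-=\overline{f_+}.$$
For example, if $u=x(v)$ with $v$ large, then $\ell_u(x)=\log(u-x)$ has
$$(\ell_u)_0=\log\gamma v,\qquad(\ell_u)_+=\log(1-w/v).\tag{2.2}$$

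Determine $b$ from $rb+\gamma(g_1+\kappa)=ra$, and put
$$Y=\gamma^rw^r(1-\kappa/w)\,e^{-g_-}=x^r-ra\,x^{r-1}+\cdots .$$
At $g=0$, the zeros of $Y-\bar Y$ are the roots of
$$w^{2r}-\kappa w^{2r-1}+\kappa w-1.\tag{2.3}$$
Let $\Delta(\kappa)$ be its discriminant, and note that $\Delta(0)\neq0$. Where $\Delta\ne0$, the roots deform uniquely with $g$. They consist of $\pm1$ and a set of *nodes* $V=\{w_j^{\pm1}:1\le j<r\}$. Weierstrass preparation defines $\mu(x)$, vanishing at $g=0$, by
$$Y-\bar Y=\gamma(w-w^{-1})\,e^{\mu(x)}\prod_j\big(x-x(w_j)\big).$$

Put $\psi=\phi+K\mu$. Given $\beta_1,\dots,\beta_{r-1}$, put $\beta_{w_j}=\beta_j$ and $\beta_{1/w_j}=K-\beta_j$. With all sums over $n>0$, define
$$W=-(-1)^{\binom r2}\,\frac{\exp\big(\frac12\sum ng_n^2-\sum g_{2n}+g_+(\kappa)-\frac12\mu(x(1))-\frac12\mu(x(-1))\big)}{\gamma^{r^2+1}\prod_j(w_j-w_j^{-1})},$$
$$\begin{aligned}\mathcal Z_\beta={}&W^\chi\,p^{-c_1(c_1-K)/2}\,\gamma^{(r-1)c_1K}\prod_{v\in V}v^{-c_1\beta_v}\prod_{\{v,v'\}}(1-vv')^{\beta_v\beta_{v'}}\\&\times\exp\Big(\operatorname{Res}\nu\,d\log Y+c_1\psi_0-\tfrac12\sum n\psi_n^2+K\sum\psi_{2n}+\sum_{v\in V}\beta_v\psi_+(v)\Big).\end{aligned}\tag{2.4}$$
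The second product runs over unordered pairs of nodes, including $v'=v$ and excluding $v'=1/v$. Put
$$\mathbf Z=\sum_\beta\prod_jSW(\beta_j)\,\mathcal Z_\beta .$$

Replacing $(w_j,\beta_j)$ by $(1/w_j,K-\beta_j)$ multiplies $\mathcal Z_\beta$ by $(-1)^\chi$. So $\mathbf Z$ does not depend on the labelling of the nodes. The substitution $w\mapsto-w$ then shows that $\mathbf Z$ is even in $\gamma$ when $\kappa=0$.

**Theorem 3.** *Let $r\ge1$. Put $\kappa=0$ and determine $\gamma$ from $p^r=qe^{-g_0}$. Then*
$$\int_M\mathcal I=r^2\,[q^{-\chi(E)}]\,\mathbf Z .$$

For a linear form $\varsigma$, put $L_\varsigma(x)=\varsigma(\log(x-\cdot))$. We also write $\rho$ and $\sigma$ for the derivatives of $\log\mathcal Z_\beta$ with respect to $\nu$ and $\phi$. By (2.2),
$$L_\rho=\log Y,\qquad L_\sigma=c_1\log\gamma w+\psi_-+\tfrac K2\log(1-w^{-2})+\sum_v\beta_v\log(1-v/w).\tag{2.5}$$
For $\kappa=0$ it follows that
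$$L_\rho+\bar L_\rho=\log\big((-1)^rq\big)-g,\qquad L_\sigma+\bar L_\sigma=\phi+K\log(Y-\bar Y)+\text{const}.\tag{2.6}$$

For $\kappa=0$ we fix the branches that reduce at $g=0$ to $\gamma=\mathrm iq^{1/2r}$ and $w_j=e^{-\pi\mathrm ij/r}$. Then $W=r^{-1}q^{-(r^2+1)/2r}$ at $g=0$. We also put
$$\Omega=\tfrac12\log(Y/\bar Y)=r\log w+\tfrac12(g_+-g_-).$$

**Lemma 4.** *If $\kappa=0$ and $r\xi$ is integral, then*
$$q^{c_1\xi+r\xi(\xi-K)/2}\,\mathcal Z_\beta(c_1+r\xi;\mathcal I)=\epsilon^{\,r\xi\cdot\sum j\beta_j}\,\mathcal Z_\beta(c_1;\mathcal I^\xi).$$

*Proof.* We have $\operatorname{Res}f\,d\log Y=rf_0+\sum ng_nf_n$. Let $v^\circ$ be the value of the node $v$ at $g=0$. The equation $Y(v)=\bar Y(v)$ says that
$$g_+(v)+r\log(v/v^\circ)=\tfrac12\big(g_+(v)+g_+(1/v)\big).$$
Substitute these two facts into (2.4). The logarithm of the ratio of the two sides of the lemma becomes $\xi K$ times
$$\operatorname{Res}\big(\mu+\tfrac12(g-g_0)\big)\,d\Omega-\tfrac12\sum_{v\in V\cup\{\pm1\}}g_+(v).$$
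By the definition of $\mu$,
$$\mu+\tfrac12(g-g_0)=\tfrac12(g_+-g_-)+\log(1-e^{-2\Omega})-\sum_{v\in V\cup\{\pm1\}}\log(1-v/w).$$
The first two terms have zero residue against $d\Omega$. Each $-\log(1-v/w)$ has residue $\frac12g_+(v)$. ∎

For $\bar E=E\otimes(\det E)^{-1/r}$, Theorem 3 therefore reads
$$\int_M\mathcal I(\bar E)=r^2\,[q^{\mathrm{vd}/2r}]\ q^{(r^2+1)\chi/2r}\sum_\beta\prod_j\epsilon^{j\beta_jc_1}SW(\beta_j)\ \mathcal Z_\beta\big|_{c_1=0,\,a=0}.\tag{2.7}$$
Since $\mathbf Z$ is even in $\gamma$, this series contains only powers $q^{d/2r}$ with $d\equiv\mathrm{vd}\pmod 2$.

As an example, take $g=0$, $\phi=-Lx$ and $\nu=-ux^2/2$. The Donaldson invariant with insertions $L$ and $u\cdot\mathrm{pt}$ is then the coefficient of $\lambda^{\rm vd}$ in
$$r^{2-\chi}e^{(L^2/2+ru)\lambda^2}\sum_\beta\prod_j\epsilon^{j\beta_jc_1}SW(\beta_j)\,e^{\lambda\sin(\pi j/r)(K-2\beta_j)L}\prod_{\{v,v'\}}(1-vv')^{\beta_v\beta_{v'}},$$
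with $w_j=e^{-\pi\mathrm ij/r}$.

## 3. Theorem 3 in rank one

By Lemma 4 and translation of $x$, we may take $c_1=0$ and $a=0$.

By universality and multiplicativity ([EGL, §4], [GNY1, §5]), $\log\sum_nq^n\int_{S^{[n]}}\mathcal I$ is a universal linear combination of $\chi$, the coefficients of $\nu$, and the pairwise products of $K$ and the coefficients of $\phi$. The coefficients in this combination are series in $q$ and $g$. Since $\nu$ occurs linearly, the classes $\rho(x^j)$ behave as scalars under the integral. Write $\langle\cdot\rangle$ for the normalized expectation with weight $q^n\mathcal I(g,\phi,0)$.

Let $\mathbf y(x)=\prod(x-x_i)$, where the $x_i$ are the virtual Chern roots of the universal ideal sheaf. The nested Hilbert scheme $S^{[n,n+1]}$ is the projectivization of a two-term complex over each of $S^{[n]}\times S$ and $S^{[n+1]}\times S$ [Ne, §2]. If $h$ is the first Chern class of its tautological line bundle, the two push-forwards of $f(h)$ are
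$$\operatorname{Res}f(x)\,\mathbf y(x)^{-1}dx\qquad\text{and}\qquad\operatorname{Res}f(x)\,\mathbf y(x+K)\,dx.$$
The two pull-backs of $\mathcal I$ differ by the factor $e^{-g-\phi'-K\phi''/2}$, evaluated at $h$. Hence the $H^*(S)$-valued series
$$\langle\mathbf y(x+K)\rangle-q\,e^{-g-\phi'-K\phi''/2}\,\langle\mathbf y(x)^{-1}\rangle\tag{3.1}$$
is *regular*, meaning that it has no negative powers of $x$. Write $\langle\log\mathbf y\rangle=L_0+L_1+L_2$ with $L_i\in H^{2i}(S)$.

**Degree 0.** The series $e^{L_0}-qe^{-g-L_0}$ is regular, and $e^{L_0}=x+O(1/x)$. These conditions determine $L_0$ order by order in $q$. Since $Y\bar Y=-qe^{-g}$ and $Y+\bar Y$ is regular, $L_0=\log Y$. This gives the dependence on $\nu$.

**Degree 2.** The series
$$L_1(Y-\bar Y)+KY'-\bar Y\phi'$$
is regular, and $L_1=O(x^{-2})$. These conditions determine $L_1$.

Try $L_1=-L_\sigma'$, with $L_\sigma$ as in (2.5). By (2.6), the displayed expression is then invariant under the bar. It has at most simple poles at $w=\pm1$, so by invariance it has none there, and it is regular. This gives the dependence on $\phi$.

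The linearization of the degree 0 equation in $g$ is the degree 2 equation with $K=0$ and $\phi'=\delta g$. Therefore
$$\delta\log Y=-(G_-)',\qquad\text{where }G'=\delta g.\tag{3.2}$$
From now on, let $\delta=q\partial_q$ at fixed $x,g,\phi$. Then (3.2) gives $\delta\log Y=1/(1-w^2)$.

**Degree 4.** The two sides of Theorem 3 now agree up to a factor that is independent of $\phi$ and $\nu$ and equals $1$ at $q=0$. We may thus take $\phi=-K\mu$, so that $\psi=0$. It suffices to prove
$$\langle n\rangle=\chi\,\delta\log(qW)+K^2\sum_{n>0}(\delta\mu)_{2n}.\tag{3.3}$$

Put $s=\gamma(w-w^{-1})$. Then $L_1=Kl$ with $l=(1-s')/2s$. By the results in degrees 0 and 2, the covariance of two Poincaré dual components of $\log\mathbf y(x)$ is
$$U=\partial_{x_1}\partial_{x_2}\log\Big(1-\frac1{w_1w_2}\Big)\Big|_{x_1=x_2=x}=-\frac{s'^2-1}{4s^2}.$$
So the degree 4 part of (3.1) is
$$L_2(Y-\bar Y)+\tfrac12e(S)\,U\,(Y+\bar Y)+K^2\Big[\tfrac12Y''+(Yl)'+\tfrac12Yl^2+\tfrac12\bar Y\big(\mu''+(\mu'-l)^2\big)\Big].$$

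Multiply by $e^{-\mu}$ and take the residue. The first term gives $\operatorname{Res}L_2\,s\,dx=\langle n\rangle$. After integration by parts, the bracket gives
$$\operatorname{Res}\Big[\tfrac12s\coth\Omega\,(\mu'^2+l^2)+s\big(\mu'l-\tfrac12\mu''\big)\Big]dx.$$
The term in $\mu'^2$ is regular, and the last summand has residue $\frac12\operatorname{Res}\mu'dx=0$. Using $e(S)=12\chi-K^2$, we obtain
$$\langle n\rangle=\operatorname{Res}\,\coth\Omega\,\Big[\tfrac32\chi\,(s'^2-1)-\tfrac14K^2s'(s'-1)\Big]\frac{dx}s.\tag{3.4}$$

*The coefficient of $K^2$.* We have
$$\sum(\delta\mu)_{2n}=\tfrac12\operatorname{Res}\,\delta\mu\,(s'-1)\frac{dx}s,\qquad\delta\mu=\tfrac12-\tfrac12s'\coth\Omega-\delta\log s.$$
Here $(s'-1)/s=O(x^{-3})$ and $\delta\log s=O(x^{-1})$. So the coefficients of $K^2$ in (3.3) and (3.4) agree.

*The coefficient of $\chi$.* Near $w=\pm1$, put $w=\pm e^\alpha$ and expand
$$\Omega=\text{const}+A_\pm\alpha+B_\pm\alpha^3/6+\cdots,\qquad A_\pm=1+\sum(\pm1)^nng_n .$$
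The form $\coth\Omega\,d\alpha/\sinh^2\alpha$ is invariant under the bar. Its $\operatorname{Res}$ is therefore half the sum of its residues at $w=\pm1$. So the coefficient of $\chi$ in (3.4) is
$$\sum_\pm\Big(\frac{A_\pm}4-\frac1{4A_\pm}-\frac{B_\pm}{8A_\pm^2}\Big).\tag{3.5}$$

On the other side, $W=p^{-1}e^{\frac12\sum ng_n^2}(A_+A_-)^{-1/2}$. The variation of $\Omega$ at fixed $w$ is
$$-\tfrac12\coth\alpha+\partial_\alpha\Omega\cdot\frac{2\delta\gamma\cosh\alpha\pm\delta b}{2\gamma\sinh\alpha}.$$
It has no pole at $\alpha=0$, which gives $\varrho:=\delta\log\gamma=\frac14\sum_\pm A_\pm^{-1}$. Its linear term gives
$$\delta A_\pm=-\tfrac14+\frac{B_\pm}{4A_\pm}+\tfrac12\varrho A_\pm,\qquad\text{so}\qquad\delta\log(A_+A_-)=\sum_\pm\frac{B_\pm}{4A_\pm^2}.$$
Finally, $\delta g_0=1-2\varrho$, and
$$\delta\Big(g_0+\sum ng_n^2\Big)=\operatorname{Res}g\,d\frac1{1-w^2}=\tfrac12(A_++A_-)-1.$$
Together these show that $\delta\log(qW)$ equals (3.5). This proves (3.3). ∎

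## 4. Theorem 3 in higher rank

We use induction on $r$, and we may take $a=0$. Write $\mathrm{CT}$ for a constant term, $\mathrm{eu}$ for an equivariant Euler class, and $\langle\cdot\rangle_r=r^{-1}\int_M$.

When $c_1H$ and $\chi(E)$ are large, Mochizuki's theorem expresses $\langle\mathcal I\rangle_r$ as an iterated constant term ([Mo, Theorem 7.5.2]; see also [GK3, Theorem 2.1]). Applying the same theorem in rank $r-1$ to the inner $r-2$ constant terms puts it in the following form:
$$\begin{aligned}\langle\mathcal I\rangle_r=-\mathrm{CT}_t\ t^{\chi(E)}\sum_{\beta,\,n}SW(\beta)\Big\langle\int_{S^{[n]}}&\mathrm{eu}\big(\mathcal O(\beta)^{[n]}\big)\,\mathcal I(E_1+E')\\&\times\mathrm{eu}\big(R\mathrm{Hom}(F,E')+R\mathrm{Hom}(E',E_1)\big)\Big\rangle_{r-1}.\end{aligned}\tag{4.1}$$
Here $T=-t$, $E_1=I_Z(\beta)e^T$ and $F=E_1-\mathcal Oe^T$. The class $E'$ is the universal sheaf of rank $r-1$, with the complementary Chern character and with centre $t/(r-1)$.

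### 4.1 The sum over $n$

**Lemma 5.** *Let $u$ solve $T-u=qe^{-g(u)}$. For every divisor class $\beta$,*
$$\sum_nq^n\int_{S^{[n]}}\mathrm{eu}\big(\mathcal O(\beta)^{[n]}\big)\,\mathcal I(F)=e^{\beta\phi(u)+\frac12\beta(\beta-K)g(u)}\Big(1-(T-u)\frac{dg}{dx}(u)\Big)^{\beta(\beta+K)/2}.$$

*Proof.* Each coefficient is polynomial in $\beta$. So we may assume that $\beta$ is very ample, represented by a smooth curve $C$ of genus $g_C$.

The Euler class cuts out $C^{[n]}$, and there $F=\mathcal O_C(C-Z)e^T$. Let $h$ and $\vartheta$ be the point and theta divisor classes on $C^{[n]}$. By [ACGH, VIII.2],
$$\rho=0,\qquad\sigma(\phi)=\beta\phi(T-h),\qquad\zeta(g)=\big(\tfrac12\beta(\beta-K)-n-\vartheta\,\partial_x\big)g\,\big|_{x=T-h}.$$
Also $\int h^{n-k}\vartheta^k/k!=\binom{g_C}k$. Under the integral we may therefore replace $e^{-\vartheta\partial_xg}$ by $(1-h\,\partial_xg)^{g_C}$ and take the coefficient of $h^n$. Lagrange inversion gives the result. ∎

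**Lemma 6.** *Make the substitution*
$$-t=T=x(\kappa),\qquad q=(-1)^{r-1}\gamma^{2r-1}\kappa\,e^{g_0},\tag{4.2}$$
*and expand at $\kappa=\infty$. Then the rank $r$ function $\mathbf Z(\gamma,\kappa)$ satisfies*
$$\langle\mathcal I\rangle_r=-(r-1)\,\mathrm{CT}_t\mathrm{CT}_q\ (qt)^{\chi(E)}\,\mathbf Z(\gamma,\kappa).$$

*Proof.* In this proof, primes denote data of rank $r-1$. Weight the terms of (4.1) by $q^{-\chi(E_1)-\chi(E')}$.

By (2.1), the factor $\mathrm{eu}(R\mathrm{Hom}(E',\mathcal Oe^T))$ adds $\ell_T$ to $g$ and $K\ell_T$ to $\phi$ in the insertion on $E'$. Let $\gamma,b,Y'$ be the data of rank $r-1$ for $g+\ell_T$, and let $\kappa$ be the large root of $x(\kappa)=T$. By (2.2), $Y=(x-T)Y'$ is the rank $r$ function with parameter $\kappa$ and centre $0$. Moreover (4.2) holds.

The two factors involving both $F$ and $E'$ contribute the sign
$$(-1)^{(r-1)(\beta^2-n)-\beta c_1'}.$$
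By (2.1), they also add $2\log Y'$ to $g$, and $K\log Y'-2L_{\sigma'}$ to $\phi$, in the insertion on $F$. Here we use that $\rho'$ behaves as a scalar, by induction. Lemma 5 now applies, with
$$T-u=(-1)^{r-1}qe^{-g(u)}\,Y'(u)^{-2}.$$
This equation says that $Y'=\bar Y'$ at the large root $v$ of $x(v)=u$. So the nodes of $Y$ are those of $Y'$ together with $v^{\pm1}$. Put $w_{r-1}=v$ and $\beta_{r-1}=\beta$. Then $(T-x)e^{\mu'}=(u-x)e^\mu$.

The base of the power in Lemma 5, multiplied by $Y'(u)$, equals $Y\partial_x\log(Y/\bar Y)$ at $v$. Since $Y=\bar Y$ there, this is
$$R=\partial_x(Y-\bar Y)\big|_v=\gamma v\,(1-v^{-2})\,e^{\mu(u)}\prod_{j\le r-2}\big(u-x(w_j)\big).$$
By induction, it remains to prove
$$q^{-\chi}e^{\chi g(T)+\nu(T)+\beta\phi(u)}R^{\beta^2}(-1)^{(r-1)\beta^2-\beta c_1'}\,\mathcal Z'\big(g+\ell_T,\ \phi+K\ell_T-2\beta\ell_u,\ \nu\big)=\mathcal Z_\beta .$$
We have $c_1'=c_1-\beta$, $\psi'=\psi+(K-2\beta)\ell_u$ and $(K-2\beta)^2=K^2$. We compare the factors using (2.2).

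(a) The terms in $\nu$ agree because $Y=(x-T)Y'$.

(b) The new terms in $\psi$ are
$$\beta\psi(u)-\beta\psi_0+(K-2\beta)\psi_+(1/v)=\beta\psi_+(v)+(K-\beta)\psi_+(1/v).$$

(c) For each $j\le r-2$, collect the factors
$$\Big(\frac{x(w_j)-u}\gamma\Big)^{\beta K}\prod_{v'=w_j^{\pm1}}v'^{\,\beta\beta_{v'}}(1-v'/v)^{(K-2\beta)\beta_{v'}}.$$
Since $(1-v'v)(1-v'/v)=v'(x(v')-u)/\gamma$, this is the part of (2.4) that pairs $w_j^{\pm1}$ with $v^{\pm1}$.

(d) The remaining new factors without exponent $\chi$ are
$$(-1)^{\beta c_1}p^{c_1\beta-\beta^2}(\gamma v)^{(c_1-\beta)(K-2\beta)+\beta^2}(1-v^{-2})^{K^2}.$$
This equals $\gamma^{c_1K}v^{c_1(K-2\beta)}(1-v^2)^{\beta^2}(1-v^{-2})^{(K-\beta)^2}$, as required.

(e) Substituting $g+\ell_T$ and $\mu'=\mu+\ell_u-\ell_T$ into $W'$ gives
$$W'=(-1)^{r-1}\gamma^{2r-1}\kappa\,e^{-g_+(\kappa)-g_+(1/\kappa)}\,W=qe^{-g(T)}W.$$
So the factors with exponent $\chi$ agree. ∎

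### 4.2 Varying the twist

Put $Q=qt$ and $N=1+\kappa^2+\kappa b/\gamma$. By (4.2),
$$Q=p^re^{g_0}N,\qquad t=-\gamma N/\kappa,\qquad N|_{g=0}=N_0:=1+\tfrac{r-1}r\kappa^2 .$$
Let $J$ be the Jacobian of $(\log Q,\log t)$ with respect to $(\log\gamma,\log\kappa)$. Its leading value at $\kappa=\infty$ is $2r-2$.

Change variables in the double residue of Lemma 6. Each coefficient of $\mathbf Z$ is symmetric in the nodes, hence rational in $\kappa$. The residue theorem then gives
$$\langle\mathcal I\rangle_r=-\tfrac12\sum_{\kappa_0\in\mathbb C}\operatorname*{res}_{\kappa=\kappa_0}\ \mathrm{CT}_\gamma\big(Q^{\chi(E)}\,\mathbf Z\,J\big)\frac{d\kappa}\kappa.\tag{4.3}$$

At $\kappa=0$ we have $Q=p^re^{g_0}$ and $J=-\gamma\partial_\gamma\log Q$. So the term $\kappa_0=0$ equals
$$r\,[Q^{-\chi(E)}]\,\mathbf Z|_{\kappa=0}.$$
This is the value claimed in Theorem 3. It remains to remove the other residues.

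Fix the Chern classes and one coefficient of $\mathcal I$. For $n\gg0$, apply (4.3) to the sheaves $E(nH)$ with the insertion $\mathcal I^{-nH}$. The left side does not depend on $n$. By Lemma 4, neither does the term $\kappa_0=0$. Hence the sum of the other residues does not depend on $n$. We show that it tends to zero $p$-adically.

Put $\chi_n=\chi(E(nH))$. The integrand depends on $n$ only through:

- polynomials in $n$ of bounded degree, and signs;
- powers of $\gamma$, and $N_0^{\chi_n}$;
- integer powers of the roots of (2.3), which are units integral over $\mathbb Z[\kappa]$.

Our coefficient of $\mathrm{CT}_\gamma(\cdots)$ therefore has the form
$$\frac{N_0^{\chi_n-A}\,P_n(\kappa)}{B\,\Delta(\kappa)^A},\qquad P_n\in\mathbb Z[\kappa],\tag{4.4}$$
with positive integers $A,B$ independent of $n$.

Choose a nonarchimedean absolute value on $\bar{\mathbb Q}$ with $|2r-1|<1$. Suppose that $\Delta(\kappa_0)=0$, and let $w$ be a double root of (2.3). The roots are symmetric under inversion, so we may assume $|w|\le1$. The vanishing of the derivative gives
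$$\kappa_0\big(1-(2r-1)w^{2r-2}\big)=-2r\,w^{2r-1}.$$
Thus $|\kappa_0|\le1$, and $w^{2r-1}\equiv-\kappa_0$ modulo the maximal ideal. Substituting this in (2.3) gives $\kappa_0^2\equiv1$. Since $(r-1)/r\equiv-1$, we conclude that
$$|N_0(\kappa_0)|<1 .$$

The pole of (4.4) at $\kappa_0$ has bounded order, and $\chi_n\to\infty$. So the residue at $\kappa_0$ tends to zero. The sum of these residues is constant, hence zero. This proves Theorem 3. ∎

## 5. Inserting the $\chi_y$-class

It suffices to treat $y=e^m$ with $m>0$. Put $\operatorname{sh}x=e^{x/2}-e^{-x/2}$, and
$$k(x)=\log\frac{x\operatorname{sh}(x+m)}{\operatorname{sh}x},\qquad\mathsf k(x)=k(x)+k(-x).$$
By virtual Riemann–Roch and the symmetry $y\leftrightarrow1/y$ [FG],
$$\widehat\chi_{-y}(M)=(\operatorname{sh}m)^\chi\int_M\exp\big(-\operatorname{tr}k(R\mathrm{Hom}(E,E))\big).$$

We evaluate this exponential against two functionals, each specified by its value $\mathcal Z$ on $\mathcal I(g,\phi,\nu)$:

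- **(H)** one summand $\mathcal Z_\beta$, with $\kappa=a=0$ and $c_1=0$;
- **(V)** a product of $r$ rank one functionals, with first Chern classes $\xi_l$ and generic centres $a_l$. Between different factors, $k$ is replaced by $\log(\operatorname{sh}(x+m)/\operatorname{sh}x)$.

In both cases $\log\mathcal Z=\rho_g(\nu)+\mathcal Q_g(\phi)$, where $\mathcal Q_g$ is a polynomial of degree two in $\phi$. The constant terms of the kernels only rescale $q$ and the overall normalization. Descendents of degree $d$ about the centre are $O(\gamma^d)$, so everything below converges formally.

**Lemma 7.** *Let $g$ be the unique formal solution of $g(x)=-\rho_g(\mathsf k(x-\cdot))$, and put $\rho=\rho_g$. Let $\mathcal C$ be the value at the unique critical point $(\phi,\sigma)$ of*
$$\mathcal Q_g(\phi)-\sigma(\phi)+\tfrac12\sigma\sigma\big(\mathsf k(x-x')\big)-\rho\,K\sigma\big(k(x-x')\big).$$
*The functional takes the value $d^{-e(S)/2}\exp(\chi\rho\rho(k)+\mathcal C)$ on the exponential, for a universal series $d$ with constant term $1$.*

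*Proof.* Expand the exponent by (2.1). The classes $\zeta$ act as derivatives in $g$, and $\rho$ acts as the scalar $\rho_g$. By multivariate Lagrange inversion, the factor $e^{-\zeta\rho(\mathsf k)}$ evaluates everything at the fixed point $g$ and divides by
$$d=\det(1+\mathsf k\,\partial\rho_g/\partial g).$$
The factor involving $\sigma$ is Gaussian. It gives $e^{\mathcal C}\det(1-\mathsf kB)^{-b_2/2}$, where $B(f,f^*)=-\sum nf_nf^*_n$ is the Hessian of $\mathcal Q_g$.

Formula (3.2) holds in every rank, because $Y^{1/r}$ is the rank one function for $g/r$. It says that $\delta\rho(f)=B(f',\int\delta g)$. Since $\partial_x\mathsf k(x-x')=-\partial_{x'}\mathsf k(x-x')$, the two determinants are equal. Finally, $b_2+2=e(S)$. ∎

We now rewrite the equations for $g$ and $\phi$. For a linear form $\varsigma$, put
$$H_\varsigma(x)=\varsigma(\log\operatorname{sh}(x-\cdot)),\qquad h_\varsigma(x)=H_\varsigma(x)-H_\varsigma(x-m),\qquad Z=e^{h_\rho}.$$
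In case (V), $\varsigma$ is summed over the factors. Each factor has a *slit* $[b-2\gamma,b+2\gamma]$, and the bar denotes continuation through it.

Near a slit, let $L_\varsigma$ refer to that factor. Then $H_\varsigma-L_\varsigma$ is regular there, and
$$\varsigma(\mathsf k(x-\cdot))=2L_\varsigma(x)-2H_\varsigma(x)+H_\varsigma(x+m)+H_\varsigma(x-m)+\pi\mathrm i\,\varsigma(1),$$
where $\varsigma(1)$ also refers to that factor. So (2.6) becomes
$$\bar Z(x)=qZ(x+m),\qquad\bar h_\sigma(x)-h_\sigma(x+m)=K\log(Z-\bar Z)+\text{const}.\tag{5.1}$$
In case (V) with $K=0$, formulas (2.4) and (2.5) identify the constant on the $l$-th slit:
$$\text{const}=\xi_l\log p-\phi_0=-\partial\mathcal C/\partial\xi_l\pmod{2\pi\mathrm i\,\xi_l}.\tag{5.2}$$

**Lemma 8.** *Let $dh$ be a holomorphic form on the sphere $(\mathbb C/2\pi\mathrm i\mathbb Z)\cup\{\pm\infty\}$, outside disjoint discs around the points $a_l$ and $a_l+m$. Suppose that $dh(x)+dh(x+m)$ extends over the discs around the $a_l$. Put $\varsigma(f)=\frac1{2\pi\mathrm i}\sum_l\oint_{a_l}f\,dh$. Then $h=h_\varsigma+\mathrm{const}$.*

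*Proof.* By Cauchy's formula, $dh-dh_\varsigma$ extends over the discs around the $a_l$. By the hypothesis, it also extends over those around the $a_l+m$. A holomorphic form on the sphere is zero. ∎

This lemma lets us solve the equations analytically. Suppose that, for small $q$, we have functions $\log Z$ and $h$ that satisfy (5.1), and that have the periods and the singularities near $|w|=1$ prescribed by (2.5). Then $dh(x)+dh(x+m)$ is bar-invariant and nonsingular on the annulus, so it is holomorphic in $x$. The same holds for $\log Z$.

Lemma 8 now produces forms $\rho,\sigma$ satisfying (2.6). Separating positive and negative powers of $w$ gives (2.5). By uniqueness, the expansions of $\rho$ and $\sigma$ are the formal solution in Lemma 7.

## 6. Proof of Theorem 1

**Step 1: the shape of the formula.** Combine (2.7) with Lemma 7. The constant $k(0)$ multiplies $q^{1/2r}$ by $\operatorname{sh}m$. We find that $\widehat\chi_{-y}(M)$ is the coefficient of $q^{\mathrm{vd}/2r}$ in
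$$r^2A^\chi\sum_\beta\prod_j\epsilon^{j\beta_jc_1}SW(\beta_j)\,B(K,\beta).$$
Here $A=1/r+O(q^{1/2r})$ is universal, and $\log B$ is a universal quadratic form in $K$ and the $\beta_j$.

Let $b_I$ be the value of $B$ when $K^2=-1$, $\beta_j=K$ for $j\in I$, and $\beta_j=0$ otherwise. Since $\beta_j^2=\beta_jK$, the $b_I$ determine $B$ on basic classes. We must show that $A=\Phi/r$ and $b_I=q^{r/24}/D_I$.

**Step 2: normalization.** Let $S$ be a K3 surface with $\gcd(r,c_1H)=1$. Then $M$ is deformation equivalent to $S^{[\mathrm{vd}/2]}$ [Y], and every even $\mathrm{vd}\geq0$ occurs for some such $S,c_1,c_2$. The genera of these Hilbert schemes have generating series $\Phi^2$ [GS]. With the parity statement after (2.7), this gives $A=\Phi/r$.

Now blow up $S$ at a point, with exceptional curve $C$, and use the class $c_1-\ell C$. By [KLT], this multiplies $\sum_{c_2}\widehat\chi_{-y}(M)q^{\mathrm{vd}/2r}$ by $q^{r/24}\Theta_\ell$. The basic classes of the blow-up are $0$ and $C$, each with invariant $1$. Varying $c_1^2$ and using parity again, we get
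$$\sum_I\epsilon^{\ell\|I\|}b_I=q^{r/24}\Theta_\ell .\tag{6.1}$$
It now suffices to show that $b_I/f_I$ is independent of $I$.

**Step 3: the form $\rho$.** In the rest of this section, $\theta$ has modulus $\tau/r$. Put $x(u)=m/2+\log X(u)$. Then $x(u+\tau/r)=x(u)-m$. Near $\operatorname{Im}u=\operatorname{Im}\tau/2r$,
$$x(u)=\sum_{n\ge1}\frac{\operatorname{sh}(nm)}{n(1-q^{n/r})}\big(q^{n/r}e^{-2\pi\mathrm inu}-e^{2\pi\mathrm inu}\big).\tag{6.2}$$

For small $q$, this function has two critical points $u_\pm$ there. Write the critical values as $b\pm2\gamma$. Then $w$ is a coordinate on this annulus, with
$$\gamma\sim\mathrm i\,q^{1/2r}\operatorname{sh}m,\qquad e^{2\pi\mathrm iu}\sim-\mathrm i\,q^{1/2r}w .$$
Consider the region between the circle $|w|=1$ and its translate by $-\tau/r$. It maps isomorphically onto the sphere with two slits, near $0$ and $m$. Let $u(x)$ be the inverse map.

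We have $\bar u(x)=u(x+m)+\tau/r$, so $Z=e^{2\pi\mathrm iru}$ solves (5.1). Its centre is $0$, because (6.2) has no constant term. The nodes are the solutions of $Z=\bar Z$ other than $w=\pm1$. Thus $u(w_j)=u_j$ and $u(1/w_j)=u_j+j/r$, for the standard admissible system.

**Step 4: the form $\sigma$.** Put $Z_n(x)=q^nZ(x+nm)$ and
$$\Pi=\prod_{n\ge1}(1-Z_n/Z).$$
For $n\ge1$, the slit near $-nm$ exchanges $Z_n$ and $Z_{n+1}$, so $\Pi$ extends across it. For small $q$, $\Pi$ has no zeros outside the annulus around the slit at $0$. Across that slit,
$$\bar\Pi(x)=(1-Z/\bar Z)\,\Pi(x+m).$$

Now put
$$h=K\log\Pi-\sum_{v\in V}(K-\beta_v)\log\theta\big(u-u(v)\big)-\tfrac K2\log\big(\theta(u-u_+)\theta(u-u_-)\big)+cu .$$
Choose $c$ so that $h$ has period zero around the slit. This $c$ does not depend on $q$.

The function $h$ has the singularities prescribed by (2.5). The coefficients of its theta terms add up to $-rK$, so these terms contribute $K\log\bar Z+\text{const}$ to $\bar h(x)-h(x+m)$. Hence $h$ solves (5.1), and $h=h_\sigma+\text{const}$. This holds for arbitrary $\beta_j\in H^2(S,\mathbb Q)$.

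**Step 5: changing one $\beta_j$.** Let $j\notin I$. Since $\mathcal C$ is quadratic in $\beta_j$,
$$\log(b_{I\cup j}/b_I)=K\cdot\partial\mathcal C/\partial\beta_j\quad\text{at }\beta_j=K/2 .$$
Since $\mathcal C$ is a critical value, this derivative may be taken at fixed $\phi$. By (2.4), it is
$$\psi_+(w_j)-\psi_+(1/w_j)+\sum_{v\ne w_j^{\pm1}}\beta_v\log\frac{1-vw_j}{1-v/w_j}+K\log(-w_j^2).$$
By (2.5), this equals the value of $\bar L_\sigma-L_\sigma=\bar h-h$ at $w_j$, up to a constant independent of $q$.

Put $u_j^*=u_j+j/r$, and let $w\to w_j$ in the formula for $h$. Then:

- $\bar\Pi/\Pi\to-1$;
- the two theta factors at $u_j$ and $u_j^*$ have ratio tending to $-x'(u_j)/x'(u_j^*)$;
- $\theta(u-u_+)\theta(u-u_-)$ is proportional to $x'(u)\theta(u+\frac z2)\theta(u-\frac z2)$ times an integer power of $e^{2\pi\mathrm iu}$.

The factors $x'$ cancel, and $X(u_j^*)=X(u_j)$. Using $K^2=-1$, we obtain
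$$\frac{b_{I\cup j}}{b_I}=\text{const}\cdot\prod_{0\le i<r,\ i\ne j}\frac{\theta(u_j^*-t_i)}{\theta(u_j-t_i)}.$$

To find the constant, let $q\to0$. Put $v_i=w_i$ for $i\in I$ and $v_i=1/w_i$ otherwise. By (2.4), $b_I\to\prod_{i\le l}(1-v_iv_l)^{-1}$. So the left side tends to
$$-w_j^{-2}P,\qquad P=\prod_{1\le i<r,\ i\ne j}\frac{1-v_i/w_j}{1-v_iw_j}.$$
The theta product tends to $w_j^{r-1}P$. The constant is therefore $-e^{-\pi\mathrm i(r-1)j/r}$, and $b_{I\cup j}/b_I=f_{I\cup j}/f_I$. This proves Theorem 1 for the standard system.

**Step 6: other admissible systems.** The function $X(u+j/r)/X(u)$ is elliptic of order two. Hence admissible systems are related by two kinds of move, each for some $j\ne r/2$.

1. Add opposite lattice vectors to $u_j$ and $u_{r-j}$. This multiplies all the $f_I$ by one common factor.
2. Replace $(u_j,u_{r-j})$ by $(u_{r-j}-j/r,\ u_j+j/r)$. Up to a common sign, this permutes the $f_I$ according to $(\beta_j,\beta_{r-j})\mapsto(K-\beta_{r-j},K-\beta_j)$.

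The second move preserves $\sum j\beta_j$ modulo $r$, and it preserves $\prod SW(\beta_j)$. So Theorem 1 holds for every admissible system. ∎

By analytic continuation, (6.1) gives, for every admissible system,
$$\sum_I\epsilon^{\ell\|I\|}D_I^{-1}=\Theta_\ell.\tag{6.3}$$

## 7. Proof of Theorem 2

In case (V), write $\xi_l=\beta_l+\dots+\beta_r$. The value in Lemma 7 contains a factor $\prod_{i,j=1}^rd_{ij}^{-\beta_i\beta_j/2}$, for universal series $d_{ij}(a,q)=d_{ji}(a,q)$. Put $\Psi(x)=\operatorname{sh}(x+m)\operatorname{sh}(x-m)/\operatorname{sh}^2x$. The term with no points gives
$$d_{ij}=q^i\prod_{l\le i,\ n>j}\Psi(a_l-a_n)\cdot(1+O(q))\qquad(i\le j).$$
Invariance under a common twist gives $d_{ir}=q^i$. We also put $d_{i0}=1$.

On a toric surface, localization expresses the series of case (V), divided by its first term, as a product of $\chi_y$-genera of moduli spaces of framed sheaves. Its coefficients are therefore Laurent polynomials in $y^{1/2}$. So the coefficients of $d_{ij}$ are holomorphic near
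$$a^\circ=(0,m,\dots,(r-1)m).$$

By [AKL, Proposition 1.3], the same product at $a^\circ$ gives the vertical series, divided by their leading terms. The leading terms are the contributions of direct sums of line bundles [L]. For $i<j$, that of $C_{ij}$ is $q^{-i(r-j)/r}\prod_{l\le i,n>j}\Psi((n-l)m)^{-1}$. The series $C_{jj}$ has order $-j(r-j)/2r$. Thus
$$C_{ij}=q^{ij/r}/d_{ij}(a^\circ)\quad(0<i<j<r),\qquad d_{ii}(a^\circ)=0\quad(0<i<r).\tag{7.1}$$
To compute $d_{ij}$ we may put $K=0$. Fix $i$ with $0<i<r$.

### 7.1 A contour identity

For $(\alpha,q)$ near $(a^\circ,0)$, put
$$F(Z,x)=\sum_{n\in\mathbb Z}(-1)^nq^{n(n+1)/2}Z^{-n}P(x+nm),\qquad P(x)=\prod_{l=1}^r\operatorname{sh}(x-\alpha_l).$$
Then $F(Z,x+m)=-ZF(qZ,x)$.

Remove from the sphere fixed small discs around $0,m,\dots,rm$. On the complement, $F$ has a root $Z(x)$ that is holomorphic in $(x,\alpha,q)$ and equals $P(x)/P(x-m)$ at $q=0$. It satisfies $Z(\pm\infty)=e^{\pm rm/2}$. The other roots are $Z_n(x)=q^nZ(x+nm)$.

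Define $a=\alpha+O(q)$ by
$$a_1=\frac1{2\pi\mathrm i}\oint_0x\,d\log Z,\qquad a_{j+1}-a_j-m=\frac1{2\pi\mathrm i}\oint_{jm}x\,d\log Z,$$
and use $(a,q)$ as coordinates. With $\partial=\sum_{l\le i}\partial/\partial a_l$, put
$$dh=-\partial\log Z\,dx=\frac{\partial F\,dx}{Z\,F_Z},\qquad h(+\infty)=0.\tag{7.2}$$
Divided by $2\pi\mathrm i$, its periods are $1$ around the disc at $0$, $-1$ around the disc at $im$, and $0$ around the other discs. So $e^h$ is single-valued.

Now let $a$ be generic, and let $q$ be small depending on $a$. Near $x=a_l$ and $Z=0$, the curve $F=0$ is a small perturbation of
$$P(x)-ZP(x-m)-qP(x+m)/Z=0 .$$
So $Z$ extends to the complement of $2r$ short slits, near the points $a_l$ and $a_l+m$, and $\bar Z(x)=qZ(x+m)$. The $l$-th slit has centre $a_l$ in the sense of §2.1.

The form (7.2) is holomorphic on the curve and invariant under $(Z,x)\mapsto(qZ,x-m)$. Its normalized period around the $l$-th slit is $1$ for $l\le i$ and $0$ for $l>i$. By §5, the pair $Z,h$ is the solution in case (V). By (5.2), on the $l$-th slit,
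$$e^{\bar h(x)}=\frac{d_{il}}{d_{i,l-1}}\,e^{h(x+m)}.$$

Put $R(Z,x)=\prod_{j=0}^r(Z-Z_j(x))$. We claim that, for every polynomial $f$,
$$\sum_{j=0}^rd_{ij}\oint_0\frac{f(Z_j,x)\,e^{h(x+jm)}}{R_Z(Z_j,x)}\,dx=0.\tag{7.3}$$

The disc around $0$ contains the translate of the $l$-th slit by $-(l-1)m$. Crossing it exchanges the terms $j=l-1$ and $j=l$. The ratio $Z_l/Z_{l-1}$ is small except near that slit, where it is $w^{-2}(1+o(1))$. So the $Z_j$ collide only at the ends of the slits. There the sum of the integrands is single-valued, with at worst an inverse square root singularity. The sum is therefore holomorphic in the disc, which proves (7.3).

After multiplication by a power of $q$, the integrals in (7.3) are holomorphic near $(a^\circ,0)$. So (7.3) also holds at $a=a^\circ$, as an identity of Laurent series in $q$.

### 7.2 The curve at $a^\circ$

From now on, $\theta$ has modulus $r\tau$. Apply Step 3 of §6 in rank one, with modulus $r\tau$ and with $rm$ in place of $m$. It gives a function $u(x)$ with slits near $0$ and $rm$. By Lemma 8,
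$$Z^\circ:=e^{2\pi\mathrm iu}=\mathsf Y(x)/\mathsf Y(x-rm),\qquad\mathsf Y=e^{H_\rho}.$$

We check that $Z^\circ$ is the root of §7.1 at $a=a^\circ$. Consider
$$\prod_{j=0}^{r-1}\mathsf Y(x-jm)\prod_{n\ge1}(1-Z^\circ_n/Z)\prod_{n\le0}(1-Z/Z_n^\circ).$$
The slit near $-nm$ exchanges $Z^\circ_n$ and $Z^\circ_{n+r}$. For $-r<n\le0$, the ratio $\mathsf Y(x+nm)/Z_n^\circ$ is regular there. So the product is entire in $x$.

The product satisfies the functional equation of $F$. It is multiplied by $(-1)^r$ under $x\mapsto x+2\pi\mathrm i$, and it is $O(e^{r|\operatorname{Re}x|/2})$. It is therefore a constant multiple of $F$, for some $\alpha$ near $a^\circ$. The function $Z^\circ$ has centre $0$, and it is holomorphic and nonzero in the discs around $m,\dots,(r-1)m$. Hence $a=a^\circ$.

Over the disc around $0$, the sheets $Z_0$ and $Z_r$ form an annulus $\mathcal A$, with coordinate $Z$. The sheets $Z_j$ with $0<j<r$ are disjoint graphs. By the argument principle, $Z-Z_j(x)$ has exactly one zero on $\mathcal A$, and this zero is simple. So the $j$-th graph meets $\mathcal A$ in one ordinary double point.

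This point has coordinate $u=s_j+j\tau$ on $\mathcal A$, where $s_j=u(x+jm)$ is its coordinate on the graph. As $q\to0$,
$$e^{2\pi\mathrm is_j}\to-\operatorname{sh}(jm)/\operatorname{sh}((r-j)m).$$
We choose $\operatorname{Re}s_j\to-\frac12$. The symmetry $u\mapsto-u$ then gives $s_j+s_{r-j}=-1$.

The form (7.2) descends to $\mathbb C/(\mathbb Z+r\tau\mathbb Z)$. It has at most simple poles, at the points $s_j$ and $s_j+j\tau$, with opposite residues at the two branches of each double point. Its known periods now force
$$e^h=\text{const}\cdot G(u),\qquad G(u)=\frac{\theta(u-s_i-i\tau)}{\theta(u-s_i)}.$$

We have $G(u+r\tau)=q^iG(u)$ and $d_{ir}=q^i$. So the terms $j=0$ and $j=r$ of (7.3) combine into the integral of $fG\,dx/R_Z$ over $\partial\mathcal A$. The term $j=i$ vanishes by (7.1), and $G(s_i+i\tau)=0$.

The form $dx/R_Z$ has opposite nonzero residues on the two branches at each double point. Fix $j\ne i$, and choose $f$ to vanish at all double points except the $j$-th. Then (7.3) gives $d_{ij}(a^\circ)\,G(s_j)=G(s_j+j\tau)$. By (7.1), for $i<j$,
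$$C_{ij}=q^{ij/r}\,\frac{\theta(s_j-s_i-i\tau)\,\theta(s_j-s_i+j\tau)}{\theta(s_j-s_i)\,\theta(s_j-s_i+(j-i)\tau)}.\tag{7.4}$$

### 7.3 The modular transformation

As a function of $s$, the theta function $\theta(\frac s{r\tau}|-\frac1{r\tau})$ is proportional to
$$\hat\theta(s)=e^{\pi\mathrm is^2/r\tau}\,\theta(s|r\tau).$$
It follows that
$$u_j=\frac{s_{r-j}-j\tau}{r\tau}$$
is an admissible system at $(-1/\tau,z/\tau)$. Use this system, and define $\tilde C_I$ by solving the equation of Theorem 2 for $C_I$. We must show that $\tilde C_I=C_I$. The two families share three properties.

**(a) They have the same off-diagonal series.** For $i<j$, the series $\tilde C_{ij}=f_{\{i\}}f_{\{j\}}/(f_\emptyset f_{\{i,j\}})$ is the theta quotient in (7.4), with $\hat\theta$ in place of $\theta$. The Gaussian factors contribute $q^{ij/r}$. So $\tilde C_{ij}=C_{ij}$.

**(b) Their diagonal series have the same orders.** The terms in $1/\tau$ cancel in the Gaussian factors of $f_{\{j\}}/f_\emptyset$, so this ratio is a Puiseux series in $q$. For $|n|<r$, a factor $\hat\theta(s+n\tau)$ contributes order $-|n|(r-|n|)/2r$, up to a common constant. Summing over the factors shows that $\tilde C_{jj}^{-1}$ has order $j(r-j)/2r$.

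**(c) Both satisfy (1.1).** Poisson summation gives
$$\Theta_\ell(-1/\tau,z/\tau)=(r\tau/\mathrm i)^{-1/2}e^{\pi\mathrm i(r^3-r)z^2/12\tau}\sum_{k\bmod r}\epsilon^{k\ell}\Theta_k(\tau,z).$$
So (6.3) becomes (1.1) for the $\tilde C_I$.

These three properties determine the family. Put $x_j=C_{jj}^{-1}$ and
$$x_I=C_\emptyset/C_I=\prod_{j\in I}x_j\prod_{i<j\in I}C_{ij}^{-1}.$$
The order of $x_I$ is $\frac12\big|\sum_{j\in I}\varpi_j\big|^2$, where the $\varpi_j$ are the fundamental weights of $A_{r-1}$. By (1.1),
$$\sum_{\|I\|\equiv\ell}x_I=\frac{\Theta_\ell}{\Theta_0}\sum_{\|I\|\equiv0}x_I\qquad(0<\ell<r).$$

The weight $\varpi_\ell$ is the unique shortest dominant weight in its class modulo the root lattice. So on the left, every term other than $x_\ell$ has order greater than that of $x_\ell$ by at least $1$. In the sum on the right, every term other than $x_\emptyset=1$ has order at least $1$.

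It follows that if two solutions agree to relative order $N\ge0$, then they agree to relative order $N+1$. Hence the $x_j$ are unique, and (1.1) then determines $C_\emptyset$. This proves Theorem 2. ∎
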